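# Laminations in complex projective spaces: an example in the plane and rigidity in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact, nonsingular, minimal lamination by holomorphic curves in $\mathbb P^2$ that is not an algebraic curve. This answers a question of Ghys and disproves the conjecture that no such lamination exists. We also prove, with no transverse regularity assumption, that a compact lamination in $\mathbb P^N$ with complex leaves of dimension greater than $N/2$ is a smooth algebraic variety. Thus, for $N\ge2$, non-algebraic laminations by hypersurfaces exist in $\mathbb P^N$ exactly when $N=2$. The second theorem also answers, for projective space, a question of Ni and Wolfson on Levi-flat submanifolds.

## 1. Introduction

A *$p$-dimensional lamination* in a complex manifold is a nonempty compact set $\Lambda$ covered by flow boxes. A *flow box* is a homeomorphism $\Phi$ from $\mathbb D^p\times\Sigma$ onto an open subset of $\Lambda$, where $\Sigma$ is a locally compact metric space and each $\Phi(\cdot,s)$ is a holomorphic embedding. The images of these embeddings are the *plaques*. Two plaques must meet in a set that is open in both, and so plaques join up into *leaves*. Singular points are not allowed. Smooth subvarieties and compact Levi-flat CR submanifolds are examples.

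Levi-flat manifolds with a positive line bundle embed in projective spaces of large dimension [OS]. Martínez Torres [MT] constructed generic linear systems and Lefschetz pencils on them. Ghys [Gh] and Deroin [De2] constructed projective maps for general laminations. We study how small the ambient projective space can be.

### Previous results

Motivated by the exceptional minimal set problem of Camacho, Lins Neto and Sad [CLS], Ghys [Gh] asked whether $\mathbb P^2$ contains a minimal lamination other than a compact curve (see also [Za]). The conjecture, as stated by Merker and Porten [MP], is that every lamination by complex hypersurfaces in $\mathbb P^N$, $N\geq 2$, is algebraic. Dujardin's ICM survey [Du] lists the case $N=2$ as open, with nonexistence generally expected.

*Existence.* Non-algebraic laminations by curves exist in $\mathbb P^3$ [FSW]. In $\mathbb P^2$, Deroin [De1] constructed minimal laminations that are holomorphic for Lipschitz almost complex structures arbitrarily close to the standard one. Fornæss and Sibony [FS] proved unique ergodicity for transversely Lipschitz laminations in $\mathbb P^2$, with no nontrivial example known.

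The preprint [DK], which predates [Du], announces a nontrivial lamination in $\mathbb P^2$. As I understand it, the leaves there are totally geodesic. They would then be lines, any two of which meet, so that object is not a lamination in the sense above.

*Nonexistence.* For $N\ge3$, Levi-flat hypersurfaces in $\mathbb P^N$ were excluded by Lins Neto [LN] in the real analytic case, by Siu [Si] in the smooth case, and by Cao and Shaw [CS] in the Lipschitz case. Lins Neto also excluded exceptional minimal sets of codimension one holomorphic foliations for $N\ge 3$. Ni and Wolfson [NW] excluded real analytic Levi-flat submanifolds of real dimension $2p+1\ge N+2$, and posed the smooth case as an open problem.

### New results

**Theorem A.** *For every $\epsilon>0$ there is a one-dimensional lamination $\Lambda\subset\mathbb P^2$ with the following properties.*

1. *$\Lambda$ is locally the product of a disc and a Cantor set, and every leaf is dense in $\Lambda$. In particular, no leaf is compact.*
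2. *The holonomy maps are bi-Lipschitz.*
3. *$\Lambda$ has Hausdorff dimension less than $2+\epsilon$, and lies within distance $\epsilon$ of the four lines $XYZ(X-Z)=0$.*

**Theorem B.** *If $2p>N$, every $p$-dimensional lamination in $\mathbb P^N$ consists of one compact leaf, and so is a smooth algebraic variety.*

**Corollary C.**

1. *For $N\ge2$, $\mathbb P^N$ contains a non-algebraic lamination by complex hypersurfaces if and only if $N=2$.*
2. *$\mathbb P^N$ contains no closed $C^2$ Levi-flat CR submanifold of hypersurface type and real dimension $2p+1\ge N+2$.*
3. *Every smooth projective surface contains a one-dimensional lamination without compact leaves.*

Parts 1 and 2 follow at once from the theorems. Part 3 is proved in §6.

Our example is not invariant under a holomorphic foliation (§6). We therefore do not settle the exceptional minimal set problem for holomorphic foliations, or the existence of Levi-flat hypersurfaces in $\mathbb P^2$ (see [Sh]).

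### Idea of the construction

Consider the lines $P=\{Y=0\}$, $A_0=\{X=0\}$, $A_1=\{X=Z\}$ and $B=\{Z=0\}$. Near each we place a Cantor set of sheets. We join the sheets by thin necks at the intersection points, following the pattern
$$P\to A_0\to B\to P,\qquad P\to A_1\to B\to P .$$
The difference of two nearby sheets is approximately a section of a positive normal bundle, so it tends to have zeros. We place all these zeros in the holes where the necks are attached, which passes them on to the next sheets. Since $P$ has two successors, the zeros can be shared out so that their number per sheet stays bounded. They are pushed to infinity along a tree, and no two sheets ever cross.

The combinatorics resembles Hirsch's foliation [Hi]. Branched surfaces were used for this problem in [De1].

### Conventions for §§2–6

The parameter $\delta>0$ is sufficiently small. Constants $C$ and $O(\cdot)$ are independent of $\delta$ and of all indices. Constants $C_\delta$ may depend on $\delta$. The supremum norm is $\|\cdot\|$.

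A bounded holomorphic function on an annulus $r<|t|<R$ splits as $h=h^++h^-$, where $h^+$ contains the nonnegative powers of $t$ and $h^-$ the negative ones. We have $|h^+|\le C\|h\|$ on $|t|<R$ and $|h^-(t)|\le C\|h\|/|t|$ on $|t|>r$, with $C=C(r,R)$. Put
$$\mathbb A=\{\tfrac12<|t|<2\},\qquad \mathbb A'=\{\tfrac12<|t|<4\},\qquad \mathbb A''=\{\tfrac14<|t|<2\}.$$

## 2. Pieces and necks

Use the three affine charts
$$(z_0,w_0)=(X/Z,Y/Z),\quad (z_1,w_1)=(Z/Y,X/Y),\quad (z_2,w_2)=(Y/X,Z/X).$$
The transition from each chart to the next, in cyclic order, is
$$(z',w')=(1/w,\;z/w).\tag{1}$$

There are four *types* $T$. Each has a chart, a slope $a$, a set of holes $b$, and a successor $T^b$ at each hole.

| type | chart | slope | holes | successors |
|---|---|---|---|---|
| $P$ | 0 | 0 | $0,1$ | $P^0=A_0,\ P^1=A_1$ |
| $A_0$ | 1 | 0 | $0$ | $B$ |
| $A_1$ | 1 | 1 | $0$ | $B$ |
| $B$ | 2 | 0 | $0$ | $P$ |

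In its own chart, the line $T$ is $w=az$. The slope of $T^b$ is $b$.

Let $K=\{0,1\}^{\mathbb N}$ and $V=\{P,A_0,A_1,B\}\times K$. Define the *child* $x^b$ of $x\in V$ at the hole $b$ by
$$(P,\alpha)^b=(A_b,\alpha),\qquad (A_a,\alpha)^0=(B,a\alpha),\qquad (B,\alpha)^0=(P,\alpha),\tag{2}$$
where $a\alpha$ denotes concatenation. Every element of $V$ has exactly one parent.

With $b$ running over the holes of $T$, set
$$\Omega_T=\{|z|<2/\delta,\ |z-b|>\delta^2/2\},\qquad u_T(z)=z^2+\sum_b\frac1{z-b}.$$
For each $x\in V$ of type $T$ we seek a function $v_x\in H^\infty(\Omega_T)$. It defines a *piece* $\Gamma_x\subset\mathbb P^2$, namely the graph, in the chart of $T$, of
$$w=f_x(z):=az+\delta^3\big(u_T(z)+v_x(z)\big),\qquad z\in\Omega_T.$$
The lamination will be $\Lambda=\bigcup_x\Gamma_x$.

Define rescaled restrictions of a function $v$ on $\Omega_T$ by
$$(R_\infty v)(t)=(\delta/t)^2\,v(t/\delta)\quad(t\in\mathbb A''),\qquad (R_bv)(t)=\delta^2t\,v(b+\delta^2t)\quad(t\in\mathbb A').$$
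For a family $v=(v_x)$ and $x=y^b$, put
$$(Iv)_x=R_\infty v_x,\qquad (Jv)_x=R_bv_y.$$

Let $x=y^b$, and let $(z,w)$ and $(z',w')$ be the charts of $y$ and $x$. On their overlap use the coordinates
$$t=(z-b)/\delta^2,\qquad \tau=\delta/w=\delta z'.$$
By (1), $w'-bz'=\delta t\tau$. So the ends of the two pieces have equations
$$\Gamma_y:\ \tau=\frac{t}{1+\varphi_x(t)}\quad(t\in\mathbb A'),\qquad\quad \Gamma_x:\ t=\tau\,(1+\psi_x(\tau))\quad(\tau\in\mathbb A''),$$
where
$$\varphi=\varphi^0+g+Jv,\qquad \psi=\psi^0+Iv.\tag{3}$$
Here $\varphi^0_x=R_bu_{\mathrm{type}(y)}-1$ and $\psi^0_x=R_\infty u_{\mathrm{type}(x)}-1$. Both are $O(\delta^2)$ and depend only on the type of $x$. The term $g$ comes from the slope of $A_1$:
$$g_x(t)=\delta t^2\ \text{ if }x=(B,1\alpha)\text{ for some }\alpha,\qquad g_x=0\ \text{ otherwise}.$$

The next lemma expresses the matching of two ends as an equation with no loss of domain. For small $\varphi\in H^\infty(\mathbb A')$ and $\psi\in H^\infty(\mathbb A'')$, define
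$$Q(\varphi,\psi)=\Big[\varphi\big(t(1+\psi(t))\big)-\varphi(t)\Big]^+ +\Big[\psi(t)-\psi\Big(\frac t{1+\varphi(t)}\Big)\Big]^- .$$
The first bracket is split on $1<|t|<2$, and the second on $\frac12<|t|<1$.

**Lemma 1.** *On a small ball about $0$, $Q$ is a holomorphic map into $H^\infty(\mathbb A)$ with $\|Q(\varphi,\psi)\|\le C\|\varphi\|\|\psi\|$. If $\psi-\varphi=Q(\varphi,\psi)$ on $\mathbb A$, then both of the following functions vanish identically:*
$$d_1(\tau)=\psi(\tau)-\varphi\big(\tau(1+\psi(\tau))\big)\qquad(0.55<|\tau|<2),$$
$$d_2(t)=\psi\big(t/(1+\varphi(t))\big)-\varphi(t)\qquad(0.5<|t|<1.9).$$

*Proof.* In both compositions defining $Q$, the argument stays in a fixed compact subset of the domain of the outer function. Cauchy's estimates give the first assertion.

The equation says that $d_1^+=0$ and $d_2^-=0$. Let $\sigma(t)=t/(1+\varphi(t))$. Then $\sigma\cdot(1+\psi\circ\sigma)=t+\sigma d_2$. Near $|t|=1$ it follows that
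$$d_1(\sigma(t))=d_2(t)\Big(1-\sigma(t)\int_0^1\varphi'\big(t+r\sigma(t)d_2(t)\big)\,dr\Big).$$
The last factor is close to $1$.

Suppose $d_2\not\equiv0$, and choose a circle $c=\{|t|=r_0\}$, with $r_0$ near $1$, on which $d_2$ has no zero. Then $d_2$ along $c$ and $d_1$ along the Jordan curve $\sigma(c)$ have the same winding number. This number is at least $0$, because $d_2$ extends holomorphically inside $c$. It is at most $-1$, because $d_1$ extends holomorphically outside $\sigma(c)$ and vanishes at infinity. This contradiction gives $d_2\equiv0$, and hence $d_1\equiv0$. ∎

We will therefore solve
$$\psi_x-\varphi_x=Q(\varphi_x,\psi_x)\qquad(x\in V).\tag{4}$$
By Lemma 1, a small solution has the following gluing property.

**(G)** *If $x=y^b$, the points of $\Gamma_y$ with $0.5<|t|<1.9$ lie on $\Gamma_x$, and the points of $\Gamma_x$ with $0.55<|\tau|<2$ lie on $\Gamma_y$.*

## 3. Model differences and weights

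A *node* is a pair $\nu=(T,\omega)$, where $\omega$ is a finite binary word. Applied to finite words, the rules (2) make the nodes into a tree with root $o=(B,\emptyset)$. Let $|\nu|$ be the distance from $\nu$ to $o$.

For distinct $x,x'\in V$ of the same type $T$, let $x\wedge x'=(T,\omega)$, where $\omega$ is the longest common prefix of their sequences. We now prescribe a model for $v_x-v_{x'}$ that depends only on this node.

Let $k(\omega)=13$ if $\omega$ contains a $1$, and $k(\omega)=2$ otherwise. Define an integer $\kappa(\nu)$ and a function $s_\nu$ as follows.

| $\nu$ | $\kappa(\nu)$ | $s_\nu(z)$ |
|---|---|---|
| $(B,\omega)$ | $k(\omega)$ | $z^{k(\omega)+2}$ |
| $(P,\omega)$ | $k(\omega)+3$ | $z^{k(\omega)-4}(z-1)^9$ |
| $(A_a,\omega)$ | $k(a\omega)-3$ | $z^{k(a\omega)-1}$ |

Since $k(0\omega)=k(\omega)$ and $k(1\omega)=13$, in every case
$$s_\nu=\prod_b(z-b)^{\kappa(\nu^b)-1},\qquad \deg s_\nu=\kappa(\nu)+2,\qquad \kappa(\nu)+2\kappa(\nu^b)\ge3.$$
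Only finitely many functions $s_\nu$ occur, and $s_\nu$ has no zero or pole on $\overline{\Omega_T}$. Moreover,
$$R_\infty s_\nu=(t/\delta)^{\kappa(\nu)}(1+O(\delta)),\qquad R_bs_\nu=\pm(\delta^2t)^{\kappa(\nu^b)}(1+O(\delta)).$$

Using the sign in the last formula, define
$$c(o)=\delta,\qquad c(\nu^b)=\pm\,\delta^{\kappa(\nu)+2\kappa(\nu^b)}c(\nu),$$
$$\gamma_\nu(z)=c(\nu)\,\delta^{\kappa(\nu)}s_\nu(z),\qquad m_\nu(t)=c(\nu)\,t^{\kappa(\nu)}.$$
The model differences $\gamma_\nu$ then match across the necks:
$$R_\infty\gamma_\nu=m_\nu\,(1+O(\delta)),\qquad R_b\gamma_\nu=m_{\nu^b}\,(1+O(\delta)).\tag{5}$$

Define the weights
$$W(\nu)=\delta^{-|\nu|/4}\,|c(\nu)|.$$
Each step down the tree multiplies $W$ by $\delta^{\kappa(\nu)+2\kappa(\nu^b)-1/4}\le\delta$. We claim that, for $i\in\{0,1\}$,
$$W(\nu)\le\delta,\qquad W(T,\omega i)\le\delta\,W(T,\omega).\tag{6}$$
The first inequality is clear. For the second, the path from $o$ to $(T,\omega i)$ begins with three steps to $(B,i)$. It continues as the path from $o$ to $(T,\omega)$ with $i$ appended to every word. Appending a letter never decreases $\kappa$, so (6) follows.

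For an annulus $D$, let $\mathcal L(D)$ be the Banach space of families $e=(e_x)_{x\in V}$ in $H^\infty(D)$ with finite norm
$$\|e\|_*=\max\Big\{\delta^{-1/2}\sup_x\|e_x\|,\ \ \sup_{x\ne x'\text{ of the same type}}\frac{\|e_x-e_{x'}\|}{W(x\wedge x')}\Big\}.$$
Note that $\|g\|_*\le C$ and $\|\varphi^0\|_*+\|\psi^0\|_*\le C\delta^{3/2}$.

The *coefficients* of a family are
$$e[T]=e_{(T,0^\infty)},\qquad e[\nu]=e_{(T,\omega10^\infty)}-e_{(T,\omega0^\infty)}\quad\text{for }\nu=(T,\omega).$$
A continuous family is recovered from its coefficients by the telescoping series
$$e_{(T,\alpha)}=e[T]+\sum_{\omega:\ \omega1\text{ is a prefix of }\alpha}e[(T,\omega)].\tag{7}$$
Conversely, by (6), any coefficients with $\|e[\nu]\|\le \text{const}\cdot W(\nu)$ define a continuous family through (7). Summing geometric series shows that $\|e\|_*$ is equivalent, with absolute constants, to
$$\max\Big\{\delta^{-1/2}\max_T\|e[T]\|,\ \ \sup_\nu\|e[\nu]\|/W(\nu)\Big\}.\tag{8}$$

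## 4. Solving the gluing equations

**Lemma 2.** *There is a linear map $S$ taking $e\in\mathcal L(\mathbb A)$ to a family $v=Se$, with $v_x\in H^\infty(\Omega_{\mathrm{type}(x)})$, such that:*

(a) *$\|v_x-v_{x'}\|\le C_\delta W(x\wedge x')\|e\|_*$ for distinct $x,x'$ of the same type;*

(b) *$IS:\mathcal L(\mathbb A)\to\mathcal L(\mathbb A'')$ and $JS:\mathcal L(\mathbb A)\to\mathcal L(\mathbb A')$ have norm at most $C$;*

(c) *$\|(I-J)Se-e\|_*\le C\delta^{1/4}\|e\|_*$ in $\mathcal L(\mathbb A)$;*

(d) *$(ISg)[o]=\delta t^2$ and $(JSg)[o]=0$.*

*Proof.* Assume $\|e\|_*\le1$, and write $e[\nu]=m_\nu h_\nu$. Then $\|h_\nu\|\le C\delta^{-|\nu|/4}$. Define $v$ by its coefficients:
$$v[\nu](z)=\gamma_\nu(z)\Big(h_\nu^+(\delta z)-\sum_b h_{\nu^b}^-\Big(\frac{z-b}{\delta^2}\Big)\Big),$$
$$v[T](z)=z^2\,e[T]^+(\delta z)-\sum_b\frac1{z-b}\,e[T^b]^-\Big(\frac{z-b}{\delta^2}\Big)-\mathbf 1_{T=A_1}\,\frac1z\,(m_oh_o^-)\Big(\frac z{\delta^2}\Big).$$
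We have $\|v[\nu]\|\le C_\delta W(\nu)$, which gives (a).

The coefficients of $Iv$ are obtained by applying $R_\infty$ to those of $v$. By (2), the coefficients of $Jv$ are
$$(Jv)[\nu^b]=R_bv[\nu],\qquad (Jv)[T^b]=R_bv[T]\ \ (T\ne A_1),\qquad (Jv)[o]=R_0\big(v[A_1]-v[A_0]\big).$$

First consider $v[\nu]$. At $z=t/\delta$ with $t\in\mathbb A''$, each term $h^-_{\nu^b}$ is $O(\delta^3\|h_{\nu^b}\|)$. By (5),
$$R_\infty v[\nu]=m_\nu h_\nu^++O(\delta W(\nu)).$$
At $z=b+\delta^2t$ with $t\in\mathbb A'$, the term from the other hole $b'$, if there is one, is $O(\delta^2\|h_{\nu^{b'}}\|)$. The term $h_\nu^+$ is $O(\delta^{-|\nu|/4})=O(\delta^{1/4}\delta^{-|\nu^b|/4})$. Hence
$$R_bv[\nu]=-m_{\nu^b}h_{\nu^b}^-+O(\delta^{1/4}W(\nu^b)).$$

Next consider $v[T]$. Since $|m_oh_o^-(t)|\le C\delta|t|$ for $|t|>\frac12$, the last term contributes $O(\delta)$ to $R_\infty v[A_1]$. The other terms are estimated as above, and we get
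$$R_\infty v[T]=e[T]^++O(\delta),\qquad R_bv[T]=-e[T^b]^--\mathbf 1_{T=A_1}m_oh_o^-+O(\delta^2).$$

Thus for every type $T$ and every node $\nu$, including $o$,
$$(Iv)[T]=e[T]^++O(\delta),\qquad (Jv)[T]=-e[T]^-+O(\delta),$$
$$(Iv)[\nu]=m_\nu h_\nu^++O(\delta^{1/4}W(\nu)),\qquad (Jv)[\nu]=-m_\nu h_\nu^-+O(\delta^{1/4}W(\nu)).$$
By (8), these estimates prove (b) and (c).

Finally, the only nonzero coefficient of $g$ is $g[o]=m_o$. So the only nonzero coefficient of $Sg$ is $(Sg)[o]=\gamma_o=\delta^3z^4$. This gives (d). ∎

**Proposition 3.** *Equation (4) has a solution $v$ with $\|\varphi_x\|+\|\psi_x\|\le C\delta^{1/2}$ and*
$$\|v_x-v_{x'}\|\le C_\delta W(x\wedge x'),\qquad \delta^3\|v_x\|\le C\delta^{3/2}.\tag{9}$$
*Moreover, for all $\alpha,\beta\in K$,*
$$R_\infty\big(v_{(B,1\alpha)}-v_{(B,0\beta)}\big)=\delta t^2+O(\delta^{5/4}),\qquad R_0\big(v_{(A_1,\alpha)}-v_{(A_0,\beta)}\big)=O(\delta^{5/4}).\tag{10}$$

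*Proof.* For $e$ in the ball $\|e-g\|_*\le1$ of $\mathcal L(\mathbb A)$, let $v=Se$ and define $y=(\varphi,\psi)$ by (3). By Lemma 2(b), $\|y\|_*\le C$, and $y$ is a $C$-Lipschitz function of $e$. In particular $\|y_x\|\le C\delta^{1/2}$. Equation (4) says that $e$ is a fixed point of
$$\Psi(e)=g+\varphi^0-\psi^0+\big(e-(I-J)Se\big)+Q(y),$$
where $Q$ is applied separately at each $x$.

On a ball of radius $C\delta^{1/2}$, Lemma 1 and Cauchy's estimates give $\|Q\|\le C\delta$, $\|DQ\|\le C\delta^{1/2}$ and $\|D^2Q\|\le C$. Hence $\|Q(y)\|_*\le C\delta^{1/2}$.

For two such families $y,\tilde y$, write
$$Q(y_x)-Q(\tilde y_x)=M_x(y_x-\tilde y_x),\qquad M_x=\int_0^1DQ\big(\tilde y_x+r(y_x-\tilde y_x)\big)\,dr.$$
Then $\|M_x\|\le C\delta^{1/2}$ and $\|M_x-M_{x'}\|\le CW(x\wedge x')$. Also $\|y_x-\tilde y_x\|\le\delta^{1/2}\|y-\tilde y\|_*$. These bounds give
$$\|Q(y)-Q(\tilde y)\|_*\le C\delta^{1/2}\|y-\tilde y\|_* .$$

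With Lemma 2(c), this shows that $\Psi$ is a contraction of the ball into itself. Its fixed point satisfies $\|e-g\|_*\le C\delta^{1/4}$.

The first bound in (9) is Lemma 2(a). Since $R_\infty v_x$ and all $R_bv_x$ are $O(\delta^{1/2})$, we have $|v_x|\le C\delta^{-3/2}$ near every boundary circle. The maximum principle gives the second bound.

By Lemma 2(b) and (d), $(Iv)[o]=\delta t^2+O(\delta^{5/4})$ and $(Jv)[o]=O(\delta^{5/4})$. By (6) and (7), the left sides of (10) differ from these two coefficients by $O(\delta^2)$. ∎

Fix this solution from now on.

## 5. Pieces in the same chart are disjoint

**Proposition 4.** *Let $x\neq x'$ have the same type $T$, and let $\nu=x\wedge x'$. There is a constant $\lambda\ne0$ such that*
$$\Big|\frac{v_x-v_{x'}}{\lambda\,\gamma_\nu}-1\Big|\le\frac15\quad\text{on }\Omega_T.$$
*In particular, $\Gamma_x\cap\Gamma_{x'}=\emptyset$.*

*Proof.* Fix $\alpha,\beta\in K$. For every node $\nu=(T,\omega)$, put
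$$x_\nu=(T,\omega1\alpha),\qquad x'_\nu=(T,\omega0\beta),\qquad H_\nu=(v_{x_\nu}-v_{x'_\nu})/\gamma_\nu .$$
Up to order, every pair in the statement arises in this way. By (9),
$$\|H_\nu\|\le C_\delta\,\delta^{-|\nu|/4}.\tag{11}$$

*Step 1: comparison across a neck.* Let $\mu=\nu^b$, so that $x_\mu$ and $x_\mu'$ are children of $x_\nu$ and $x_\nu'$. Subtract the equations (4) at $x_\mu$ and $x'_\mu$. The terms $\varphi^0$, $\psi^0$ and $g$ cancel, the last because $\mu\ne o$. Using (5) and $\|DQ\|\le C\delta^{1/2}$, and dividing by $m_\mu$, we obtain
$$|H_\mu(t/\delta)-H_\nu(b+\delta^2t)|\le C\delta^{1/2}\big(\|H_\nu\|+\|H_\mu\|\big)\qquad(t\in\mathbb A).\tag{12}$$

By Cauchy's formula, $H_\nu=F_\nu+\sum_bG_{\nu,b}$. Here $F_\nu$ is bounded and holomorphic on $|z|<2/\delta$, while $G_{\nu,b}$ is bounded and holomorphic on $|z-b|>\delta^2/2$ and vanishes at infinity. Put
$$p_\nu=\|F_\nu\|,\qquad q_\nu=\max_b\|G_{\nu,b}\|.$$
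These numbers also satisfy the bound (11). The Schwarz lemma gives, on $\mathbb A$,
$$H_\mu(t/\delta)=F_\mu(t/\delta)+O(\delta^3q_\mu),$$
$$H_\nu(b+\delta^2t)=F_\nu(b)+G_{\nu,b}(b+\delta^2t)+O\big(\delta^2(p_\nu+q_\nu)\big).$$
Insert these in (12), and separate the nonnegative and negative powers of $t$. This gives
$$\|F_\mu-F_\nu(b)\|+\|G_{\nu,b}\|\le C\delta^{1/2}(p_\nu+q_\nu+p_\mu+q_\mu).$$
Since $p_\mu\le p_\nu+\|F_\mu-F_\nu(b)\|$, we can absorb $p_\mu$. With $\theta=C\delta^{1/2}$ for a larger $C$,
$$\|F_\mu-F_\nu(b)\|+\|G_{\nu,b}\|\le\theta\,(p_\nu+q_\nu+q_\mu).\tag{13}$$

*Step 2: $q_\nu\le3\theta p_\nu$ for every $\nu$.* Suppose $q_\nu>3\theta p_\nu$. Choose $b$ with $\|G_{\nu,b}\|=q_\nu$, and let $\mu=\nu^b$. Then (13) gives $q_\nu\le q_\nu/3+\theta q_\nu+\theta q_\mu$, so
$$q_\mu\ge q_\nu/(2\theta).$$
It follows that $p_\nu\le\frac23q_\mu$, and then (13) gives $p_\mu\le q_\mu$. Thus $q_\mu>3\theta p_\mu$, and the argument can be repeated at $\mu$.

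We obtain an infinite path in the tree along which $q$ grows at each step by a factor of at least $(2\theta)^{-1}>2\delta^{-1/4}$. This contradicts (11).

*Step 3: induction from the root.* By Step 2 and (13),
$$\|F_{\nu^b}-F_\nu(b)\|\le2\theta p_\nu.\tag{14}$$
By (10), $H_o(t/\delta)=1+O(\delta^{1/4})$ on $\mathbb A$. Taking nonnegative powers gives $\|F_o-1\|\le C\delta^{1/4}$.

Put $\lambda_o=1$ and $\lambda_{\nu^b}=F_\nu(b)$. We claim that $\lambda_\nu\ne0$ and $\|F_\nu-\lambda_\nu\|\le|\lambda_\nu|/10$. This holds at $o$. If it holds at $\nu$, then $|\lambda_{\nu^b}|\ge0.9|\lambda_\nu|$ and $p_\nu\le1.1|\lambda_\nu|$, so (14) proves it at $\nu^b$.

Step 2 now gives $\|H_\nu-\lambda_\nu\|\le|\lambda_\nu|/10+2q_\nu\le|\lambda_\nu|/5$. ∎

**Lemma 5.** *A piece of type $A_0$ and a piece of type $A_1$ are disjoint.*

*Proof.* The difference of the two graphing functions is $z(1+\delta^3\Delta/z)$, where $\Delta=v_{(A_1,\alpha)}-v_{(A_0,\beta)}$. Near the inner boundary, (10) gives $|\Delta|\le C\delta^{-3/4}$, so $|\delta^3\Delta/z|\le C\delta^{1/4}$. Near the outer boundary, (9) gives $|\delta^3\Delta/z|\le C\delta^{5/2}$. By the maximum principle, the difference has no zero. ∎

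## 6. Proof of Theorem A and Corollary C(3)

Let $\Lambda=\bigcup_{x\in V}\Gamma_x$. By (9), $f_x$ depends continuously on $x$, and on all of $\Omega_T$,
$$f_x(z)=az+\delta^3u_T(z)+O(\delta^{3/2}),\qquad |f_x(z)-az|<5\delta.\tag{15}$$

**Compactness.** Call the part of $\Gamma_x$ over $\{|z|\le1.7/\delta,\ |z-b|\ge0.7\delta^2\}$ its *core*. In the necks, $t/\tau=1+O(\delta^{1/2})$. So by (G), a point of $\Gamma_x$ outside its core lies in the core of the parent or of a child. Hence $\Lambda$ is the union of the cores. This union is compact because $V$ is compact.

It also follows that $\Lambda$ is covered by the four open sets
$$U_T=\{|z|<1.8/\delta,\ \ |z-b|>0.6\delta^2\text{ for each hole }b,\ \ |w-az|<5\delta\},$$
each written in the chart of $T$.

**Flow boxes.** We claim that *every point of $\Lambda\cap U_T$ lies on a piece whose chart is the chart of $T$.*

Let $q\in U_T\cap\Gamma_y$, where $y$ and $T$ have different charts. One of these two charts follows the other in cyclic order. Denote the earlier one by $(z,w)$ and the later one by $(z',w')$, and denote the corresponding slopes by $a$ and $a'$. From the table of types, $aa'=0$, and $a'$ is a hole of the earlier type.

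At $q$ we have $|w-az|<5\delta$ and $|w'-a'z'|<5\delta$. By (1), the second inequality reads $|z-a'|<5\delta|w|$. Since $aa'=0$, the two inequalities give $|w|<6\delta$. So the neck coordinates $t=(z-a')/\delta^2$ and $\tau=\delta/w$ satisfy
$$|t|<30,\qquad |\tau|>1/6 .$$

- Suppose $y$ belongs to the earlier chart. Then $|t|>1/2$, and (15) gives $\tau=t(1+O(\delta^{1/2}))$. Since $q\in U_T$, we have $|\tau|<1.8$, so $|t|<1.9$. By (G), $q$ lies on the piece of the child $y^{a'}$.
- Suppose $y$ belongs to the later chart. Then $|\tau|<2$, and (15) gives $\delta t\tau=\delta\tau^2+O(\delta^{3/2})$. Since $q\in U_T$, we have $|t|>0.6$, so $|\tau|>0.55$. By (G), $q$ lies on the piece of the parent of $y$.

This proves the claim.

By Proposition 4 and Lemma 5, the pieces in one chart are pairwise disjoint holomorphic graphs. They are continuously parametrized by a Cantor set. By the claim, restricting $(z,x)\mapsto(z,f_x(z))$ to a small disc times a small cylinder set gives a flow box around any given point of $\Lambda$. The plaques are the connected components of these boxes, so plaques of different boxes are compatible. Thus $\Lambda$ is a lamination.

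**Properties 1–3.** A leaf containing $\Gamma_x$ contains the pieces of all descendants of $x$. By (2), these include $(T,\omega\alpha)$ for some fixed $\alpha$, every type $T$, and every nonempty word $\omega$. Such elements are dense in $V$, so every leaf is dense. No leaf is compact, since $\Lambda$ is not a manifold.

By Proposition 4, for $x,x'$ of type $T$ and any $z,\tilde z\in\Omega_T$,
$$|f_x(z)-f_{x'}(z)|\le C_\delta\,|f_x(\tilde z)-f_{x'}(\tilde z)|.$$
So the holonomy is bi-Lipschitz.

If $x$ and $x'$ share their type and first $n$ letters, then $\|f_x-f_{x'}\|\le C_\delta\delta^n$ by (6) and (9). Hence
$$\dim_H\Lambda\le2+\frac{\log2}{\log(1/\delta)}.$$
By (15), $\Lambda$ lies within $O(\delta)$ of the four lines. Taking $\delta$ small proves Theorem A. ∎

**Proof of Corollary C(3).** Let $M$ be a smooth projective surface. Choose a finite morphism $\pi:M\to\mathbb P^2$, with reduced branch curve $D$. Take $\Lambda$ as above, with $\delta$ small.

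The manifold $\mathbb P(T\mathbb P^2)$ has real dimension $6$. Let $\tilde\Lambda$ be the subset of tangent directions to leaves. Cauchy's estimates and the dimension count above give $\dim_H\tilde\Lambda<3$. Let $\tilde D$ be the complex curve of directions that are tangent to $D$ or based at a singular point of $D$.

The group $\mathrm{PGL}_3(\mathbb C)$ has real dimension $16$ and acts transitively on $\mathbb P(T\mathbb P^2)$. So the elements $\sigma$ with $\sigma\tilde\Lambda\cap\tilde D\ne\emptyset$ form a set of dimension less than $3+2+10<16$. Choose $\sigma$ outside this set. Then $\sigma\Lambda$ avoids the singular points of $D$ and is transverse to $D$.

Over a smooth point of $D$, the map $\pi$ has the local form $(z,w)\mapsto(z^m,w)$. Disjoint plaques $w=f(z)$ pull back to disjoint plaques $w=f(z^m)$. Hence $\pi^{-1}(\sigma\Lambda)$ is a lamination. A compact leaf would project onto a compact leaf of $\sigma\Lambda$, so there is none. ∎

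**Remark.** $\Lambda$ is not invariant under any singular holomorphic foliation of $\mathbb P^2$. By Proposition 4, for $x,x'$ of type $B$, the winding number of $f_x-f_{x'}$ on a circle $|z|=r$ is $4$ or $15$. Both values occur for pairs arbitrarily close to $x_*=(B,0^\infty)$.

If the pieces were tangent to a foliation, we could choose $r$ so that the foliation is given by a holomorphic equation $dw/dz=E(z,w)$ near the corresponding loop in $\Gamma_{x_*}$. The logarithmic derivative of $f_x-f_{x'}$ would then converge uniformly on the circle to $\partial_wE(z,f_{x_*}(z))$ as $x,x'\to x_*$. The winding number would be eventually constant, a contradiction.

## 7. Proof of Theorem B

The proof is a connectedness argument for pairs of points, in the spirit of Fulton and Hansen [FH]. The index estimate is of the kind introduced by Frankel [Fr] and used in [NW]. Since leaves need not be compact, we replace Morse theory by finitely many local modifications, as in Grauert's bumping method.

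Let $\Lambda\subset\mathbb P^N$ be a $p$-dimensional lamination with $2p>N$. Then $Y=\Lambda\times\Lambda$ is a lamination of dimension $2p$. By Cauchy's estimates, all derivatives of a flow box map along the plaques are continuous on the box. On $\mathbb P^N\times\mathbb P^N$ consider the smooth function
$$\rho([x],[y])=\frac{|x\wedge y|^2}{|x|^2|y|^2}\in[0,1].$$
It is the squared sine of the Fubini–Study distance.

**Lemma 6.** *At a critical point of $\rho$ on a leaf of $Y$ with $0<\rho<1$, the real Hessian along the leaf has at least two negative eigenvalues.*

*Proof.* Choose unit representatives with $\langle x,y\rangle=c\in(0,1)$. Represent a tangent vector by $(\xi,\eta)$ with $\xi\perp x$ and $\eta\perp y$. Let $\xi',\eta'$ be the projections of $\xi,\eta$ to $\{x,y\}^\perp$. The Levi form of $\log\rho$ is
$$\frac{|\xi'\wedge y+x\wedge\eta'|^2}{1-c^2}-|\xi|^2-|\eta|^2 .$$
On the subspace $\xi'=\eta'$, which has complex codimension $N-1$, this equals
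$$\frac{2|\xi'|^2}{1+c}-|\xi|^2-|\eta|^2\le-\frac c{1+c}\big(|\xi|^2+|\eta|^2\big).$$

Since $2p-(N-1)\ge2$, the Levi form is negative definite on a complex $2$-plane $E$ tangent to the leaf. At a critical point, the Hessian $H$ of $\rho$ therefore satisfies $H(\zeta,\zeta)+H(i\zeta,i\zeta)<0$ for $0\ne\zeta\in E$. Every real $3$-dimensional subspace of $E$ contains a complex line, so $H$ is not nonnegative on any such subspace. The lemma follows. ∎

**Lemma 7.** *Let $q\in Y$ and $c=\rho(q)\in(0,1)$. There is a product neighbourhood $U$ of $q$ in a flow box with the following property. If $\tilde\rho$ is sufficiently $C^2$-close to $\rho$ on $\mathbb P^N\times\mathbb P^N$, then $\{\tilde\rho<c\}$ meets each plaque of $U$ in a path-connected set.*

*Proof.* Take real linear coordinates $(u,v)$, centred at $q$, on the polydisc factor of a flow box. Let $U=\{|u|<r,\ |v|<r'\}\times\Sigma'$, where $\Sigma'$ is a small transverse neighbourhood. We choose $r$ first, and then $r'$ and $\Sigma'$.

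If $q$ is not critical on its leaf, take $u\in\mathbb R$. Arrange that, on $\overline U$, we have $\partial_u\rho>0$ everywhere and $\rho<c$ where $u\le-r/2$.

If $q$ is critical, use Lemma 6 and take $u\in\mathbb R^2$. Arrange that, on $\overline U$, the Hessian of $\rho$ in $u$ is negative definite everywhere and $\rho<c$ where $|u|\ge r/2$.

These conditions persist for $\tilde\rho$. From any point of a plaque there is a ray in the $u$-variables along which $\tilde\rho$ does not increase, by monotonicity in the first case and concavity in the second. This ray reaches the set $\{u\le-r/2\}$ or $\{|u|\ge r/2\}$ respectively. In each plaque that set is connected and contained in $\{\tilde\rho<c\}$. ∎

**Proposition 8.** *Suppose $q_0,q_1\in Y$ are joined by a path in their leaf on which $\rho<1$. Then*
$$c:=\inf_\gamma\,\max_\gamma\rho=\max\{\rho(q_0),\rho(q_1)\},$$
*where $\gamma$ ranges over the paths in that leaf from $q_0$ to $q_1$.*

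*Proof.* Suppose $c$ is larger than the right side. Then $0<c<1$. Cover the compact set $Y\cap\{\rho=c\}$ by neighbourhoods $U_1,\dots,U_n$ from Lemma 7. Choose smooth functions $\chi_i\ge0$ on $\mathbb P^N\times\mathbb P^N$ such that:

- each $\chi_i$ vanishes near $q_0$ and $q_1$;
- $Y\cap\operatorname{supp}\chi_i\subset U_i$;
- $\sum\chi_i>0$ on $Y\cap\{\rho=c\}$.

For $0\le j\le n$, put
$$\rho_j=\rho-\varepsilon'+\varepsilon\sum_{i\le j}\chi_i .$$
Take $0<\varepsilon'<\varepsilon$ so small that Lemma 7 applies to every $\rho_j$ in every $U_i$. Also take $\varepsilon'$ smaller than the positive minimum of $\rho-c+\varepsilon\sum\chi_i$ on $Y\cap\{\rho\ge c\}$. Then $Y\cap\{\rho_n<c\}\subset\{\rho<c\}$.

By the definition of $c$, some path $\gamma$ in the leaf joins $q_0$ to $q_1$ within $\{\rho_0<c\}$. Suppose inductively that $\gamma$ lies in $\{\rho_{j-1}<c\}$. The compact set $\gamma^{-1}(\operatorname{supp}\chi_j)$ is covered by finitely many components of $\gamma^{-1}(U_j)$. It is therefore contained in finitely many disjoint closed intervals, each mapped into one plaque of $U_j$, with $\chi_j=0$ at the endpoints.

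At these endpoints $\rho_j<c$. By Lemma 7, we can replace $\gamma$ on each interval by a path in the same plaque on which $\rho_j<c$. Outside the intervals, $\rho_j=\rho_{j-1}<c$ along $\gamma$. So the new path lies in $\{\rho_j<c\}$.

After $n$ steps we have a path on which $\rho<c$. This contradicts the definition of $c$. ∎

**End of the proof.** Let $d_L$ be the intrinsic distance on a leaf $L$ of $\Lambda$, for the induced Fubini–Study metric. Finitely many relatively compact flow boxes cover $\Lambda$. So there are $r>0$ and $r'\in(0,1)$ such that closed $d_L$-balls of radius $r$ are compact in $L$, and
$$d_L(x,y)=r\quad\Longrightarrow\quad\rho(x,y)>r'.$$

Let $x,y\in L$ with $\rho(x,y)<r'$. The hyperplane $x^\perp$ meets $L$ in a proper analytic subset, whose complement is connected and contains $x$ and $y$. Hence $(x,x)$ and $(x,y)$ are joined in $L\times L$ by a path on which $\rho<1$.

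By Proposition 8, they are joined by a path on which $\rho<r'$. Along it, $d_L$ is continuous, starts at $0$, and never equals $r$. Therefore $d_L(x,y)<r$.

Now cover $\mathbb P^N$ by finitely many sets, each so small that $\rho<r'$ for any two of its points. Each meets $L$ inside a single $d_L$-ball of radius $r$. So $L$ is compact, and it is algebraic by Chow's theorem. Since $2p>N$, any two $p$-dimensional subvarieties of $\mathbb P^N$ meet. Hence $\Lambda$ has only one leaf. ∎
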